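\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathbb X}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Admissible weights above Lipschitz graphs]{The Dirichlet problem for symmetric elliptic systems above Lipschitz graphs: a characterization of the admissible weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all pairs $(p,w)$ for which the Dirichlet problem with data in $L^p(w)$ is solvable for every real, symmetric, constant coefficient elliptic system above every Lipschitz graph in $\R^n$, $n\ge3$. This happens if and only if $p\ge2$, $w\in A_s$ for all $s>p/2$, and $w$ is reverse doubling of every order below $p(n-3)/2$. The same answer holds for weighted Lorentz and Zygmund spaces. Necessity is proved by building Lipschitz graphs on which solutions concentrate on an arbitrarily prescribed set. The graphs are produced by two variational problems.
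\end{abstract}

\maketitle

\section{Introduction, Main Results, and Examples}

Fix $n\ge3$ and put $d:=n-1$. By a \emph{system} we mean an operator
\[
Lu=\big(\partial_r(a^{\alpha\beta}_{rs}\partial_su_\beta)\big)_\alpha
\]
in $\R^n$, with any finite number of components and real constant coefficients, such that
\begin{equation}\label{ell}
a^{\alpha\beta}_{rs}=a^{\beta\alpha}_{sr},\qquad
a^{\alpha\beta}_{rs}\xi_r\xi_s\eta_\alpha\eta_\beta>0\quad\text{for all real }\xi,\eta\neq0 .
\end{equation}
The Laplacian and the Lam\'e system are of this kind.

Let $\varphi:\R^d\to\R$ be Lipschitz. Write $t(x):=x_n-\varphi(x')$ and $\Omega:=\{t>0\}$, and identify $\partial\Omega$ with $\R^d$ by vertical projection. Set
\[
\Gamma(x'):=\{y\in\Omega:|y'-x'|<t(y)/2\},\qquad \N u(x'):=\sup_{\Gamma(x')}|u| .
\]
Given a weight $w$ on $\R^d$ (locally integrable and positive a.e.), we consider the problem
\begin{equation}\label{BVP}
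Lu=0\ \text{in }\Omega,\qquad \N u\in L^p(w),\qquad u\big|^{\rm n.t.}_{\partial\Omega}=f\in L^p(w).
\end{equation}
For $f\in{\rm Lip}_c$, the compactly supported Lipschitz functions, $u_f$ denotes the finite energy solution with trace $f$.

For $\varphi=0$, Martell, D. Mitrea, I. Mitrea and M. Mitrea \cite{MMMM} showed that \eqref{BVP} is well-posed, with its natural estimate, exactly when $w$ lies in the Muckenhoupt class $A_p$. In particular, in the half-space the Laplacian decides the matter for all systems. Our purpose is to find the corresponding characterization when $\varphi$ ranges over all Lipschitz functions.

We write $w\in RD_\beta$ (reverse doubling of order $\beta$) if
\[
\frac{w(P)}{w(Q)}\le C\Big(\frac{\ell(P)}{\ell(Q)}\Big)^{\beta}\qquad\text{for all cubes }P\subset Q\subset\R^d ,
\]
where $\ell(\cdot)$ is the side-length.

\begin{theorem}\label{main}
Let $1<p<\infty$ and let $w$ be a weight on $\R^{n-1}$. The following are equivalent.
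\begin{enumerate}
\item[(a)] For every system $L$ and every $M<\infty$ there is a constant $C$ such that, above every $M$-Lipschitz graph,
\begin{equation}\label{est}
\|\N u_f\|_{L^p(w)}\le C\|f\|_{L^p(w)},\qquad f\in{\rm Lip}_c .
\end{equation}
\item[(b)] $p\ge2$, $\ w\in A_s$ for every $s>p/2$, and $w\in RD_\beta$ for every $\beta<p(n-3)/2$.
\end{enumerate}
When these hold, \eqref{BVP} has a unique solution for every $L$, $\varphi$ and $f\in L^p(w)$, and it obeys \eqref{est}. If $n=3$, the validity of {\rm(a)} for $L=\Delta$ already implies {\rm(b)}.
\end{theorem}

The last assertion is false for $n\ge4$, since for $w\equiv1$ the Laplacian admits every $p\ge2$. So the principle that the Laplacian decides survives on Lipschitz graphs in dimension three, and in no higher dimension.

The main content of the theorem is the implication (a)$\Rightarrow$(b). Conical domains test a weight near one point. An $A_s$ condition concerns all measurable subsets of a cube, so a domain has to be manufactured from an arbitrary set $E$, with a Lipschitz constant independent of $E$. We use two constructions.
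\begin{itemize}
\item Where the density of $E$ grows slowly from scale to scale, a Bernoulli free boundary problem yields a graph on which $E$ has nearly the largest harmonic measure that Dahlberg's theorem allows (\S\ref{S4}).
\item Where the density grows quickly, the maximum principle rules this out. We then raise thin towers over $E$ and choose their heights variationally, so that a polyharmonic function shares its energy equally among them (\S\ref{S5}). Analytic continuation in a stiffness parameter transfers the outcome to second-order systems (\S\ref{S6}).
\end{itemize}
A stopping time argument combines the two (\S\ref{S7}).

The result extends to the weighted rearrangement invariant spaces $\X(w)$ used in \cite{MMMM}. These are normed by applying the norm of a rearrangement invariant K\"othe space $\X$ to the decreasing rearrangement $f^*_w$ with respect to $w\,dx'$. The Boyd indices $p_\X\le q_\X$ are normalized so that both equal $p$ for $L^p$.

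\begin{theorem}\label{ri}
Suppose that $2\le p_\X\le q_\X<\infty$, that $w\in A_s$ for all $s>p_\X/2$, and that $w\in RD_\beta$ for all $\beta<q_\X(n-3)/2$. Then {\rm(a)} holds with $\X(w)$ in place of $L^p(w)$. If $1<p_\X=q_\X<\infty$, these conditions are also necessary.
\end{theorem}

We do not characterize general K\"othe spaces, nor the weights admissible for one given system.

\medskip
\noindent\textbf{Example 1: Power weights.} For $w=|x'|^a$ with $a>-d$, condition (b) reads
\[
p\ge2,\qquad a\le d\,(p/2-1),\qquad d+\min\{a,0\}\ge p(d-2)/2 .
\]
For $p=2$ this is $-2\le a\le0$. For $a=0$ and $n\ge4$ it is $2\le p\le p_n:=2(n-1)/(n-3)$.

\medskip
\noindent\textbf{Example 2: Weights singular on a hyperplane.} Let $n\ge4$. The weights usually attached to the range $[2,p_n]$ are those in $A_{p/2}\cap RH_{(p_n/p)'}$; see \cite{AM}. For $p=2$ this class contains $|x_1|^a$ only when $-2/d<a\le0$, whereas (b) holds for all $-1<a\le0$. Thus the correct upper condition is reverse doubling, and not a reverse H\"older inequality.

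\medskip
\noindent\textbf{Example 3: Weighted Lorentz and Zygmund spaces.} By Theorem~\ref{ri}, condition (b) also characterizes the estimate in $L^{p,q}(w)$, $1\le q\le\infty$, and in $L^p(\log L)^a(w)$, $a\in\R$.

\medskip
We end this section with the relevant literature. The unweighted problem for the Laplacian on Lipschitz domains was solved for $p>2-\varepsilon$ by Dahlberg \cite{Da}. Systems were treated for $p$ near $2$ in \cite{DKV,FKV,Ga}, for all $p>2-\varepsilon$ when $n=3$ in \cite{DK}, and for $2-\varepsilon<p<p_n+\varepsilon$ when $n\ge4$ by Shen \cite{S4}. The exponent $p_n$ also appears in the conical polyharmonic examples of Pipher and Verchota \cite{PV}, which suggested the use of $\Delta^m$ in \S\ref{S5}.

The weighted results closest to ours are sufficient conditions, all due to Shen. They cover Morrey spaces and power weights in $L^2$ for systems \cite{S1,S3}, and Muckenhoupt weights in $L^2$ for the Laplacian \cite{S2,S5}. For one fixed domain and system, \cite{S6} shows that unweighted solvability is equivalent to a reverse H\"older inequality for solutions. In the plane, conformal mapping gives a weighted theory for the Laplacian \cite{Ke,BC}.

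Our proof of sufficiency combines Shen's localization \cite{S4} with Lerner's sparse recursion \cite{Le}. For necessity we use the minimizers of Alt and Caffarelli \cite{AC}, the variational approach to Minkowski-type problems (cf.\ \cite{Je}), translation estimates as in Savar\'e \cite{Sa}, and kernels supported in a cone as in Bogovski\u\i\ \cite{Bo}.

\section{Preliminaries}

Cubes lie in $\R^d$ and have sides parallel to the axes. The center of $Q$ is $c_Q$, and $\D_j(Q)$ is the family of its dyadic subcubes of side $2^{-j}\ell(Q)$. We put $\widehat Q:=\{x:x'\in Q,\ 0<t(x)<\ell(Q)\}$. The truncated maximal function $\N^hu$ uses only points with $t\le h$. The Hardy--Littlewood maximal operator is $\M$, and
\[
\langle g\rangle_{s,Q}:=\Big(\frac1{w(Q)}\int_Q|g|^sw\Big)^{1/s}.
\]
An $A_p$ weight is doubling and satisfies
\begin{equation}\label{Ap}
|E|/|Q|\le C\big(w(E)/w(Q)\big)^{1/p},\qquad E\subset Q .
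\end{equation}

Let $\dot H^1_0(\Omega)$ consist of the functions on $\R^n$ with gradient in $L^2$ that vanish a.e.\ off $\Omega$. Test functions are dense in it, and the form of $L$ is coercive on it by Plancherel's theorem. The solution $u_f$ differs in $\Omega$ from a compactly supported Lipschitz extension of $f$ by an element of this space.

The necessity proofs use only two consequences of (a). We say that $(T_p)$, respectively $(T^p)$, holds for $L$ if for each $M$ there is $C$ such that
\[
(T_p)\quad\fint_Q\N u_f\le C\langle f\rangle_{p,Q},\qquad\qquad
(T^p)\quad\langle\N u_f\rangle_{p,Q}\le C\|f\|_\infty ,
\]
for all $M$-Lipschitz graphs, all cubes $Q$, and all Lipschitz $f$ supported in $Q$. These conditions keep their constants when $w$ is translated, dilated, or multiplied by a number.

\begin{lemma}\label{test}
For each system, {\rm(a)} implies $(T_p)$ and $(T^p)$. If $p_\X=q_\X=p\in(1,\infty)$, the $\X(w)$ version of {\rm(a)} implies $(T_s)$ for $s>p$ and $(T^s)$ for $1<s<p$. Finally, $(T_p)$ for $\Delta$ implies $w\in A_p$.
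\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be the norm in question. For $L=\Delta$, $\varphi=0$ and $g\ge0$ we have $\N u_g\ge c\fint_Qg$ on $Q$. This gives the last assertion. Together with (a) for $\Delta$, it also gives $\|\mathbf 1_Q\|\fint_Qg\le C\|g\|$ for nonnegative $g\in{\rm Lip}_c$. By monotone convergence the same holds for nonnegative lower semicontinuous $g$, such as $\N u_f$. Hence, for $f$ supported in $Q$,
\[
\fint_Q\N u_f\le C\frac{\|f\|}{\|\mathbf 1_Q\|},\qquad \frac{\|\mathbf 1_Q\N u_f\|}{\|\mathbf 1_Q\|}\le C\|f\|_\infty .
\]
This settles the case of $L^p(w)$.

For $\X(w)$, let $\phi_j$ be the value of the fundamental function at $2^{-j}w(Q)$. By the definition of the Boyd indices,
\[
c_\varepsilon2^{-j(1/p+\varepsilon)}\le\phi_j/\phi_0\le C_\varepsilon2^{-j(1/p-\varepsilon)} .
\]
For $g$ supported in $Q$ put $g_j:=g^*_w(2^{-j}w(Q))$. Then $\sup_jg_j\phi_j\le\|g\|\le\sum_jg_{j+1}\phi_j$ and $\langle g\rangle^s_{s,Q}\approx\sum_j2^{-j}g_j^s$. Thus $c\langle g\rangle_{s_1,Q}\le\|g\|/\|\mathbf 1_Q\|\le C\langle g\rangle_{s_2,Q}$ whenever $s_1<p<s_2$.
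\end{proof}

\section{Tools for Sufficiency}

Fix $L$ and an $M$-Lipschitz graph. Let $q>2$ be the exponent of Theorem~\ref{known}, and $q'$ its conjugate.

\begin{theorem}[Main tool for sufficiency]\label{suff}
Let $q'<p<\infty$ and $w\in A_{p/q'}\cap RD_\beta$, where $\beta>\max\{p,q\}(d/q-1)$. Then \eqref{est} holds, with a constant depending on the graph only through $M$, and \eqref{BVP} is uniquely solvable with the same estimate.
\end{theorem}

Under these hypotheses we may fix $s>\max\{p,q\}$ with $\beta>s(d/q-1)$.

\begin{lemma}\label{RH}
If $v\in H^1(\widehat{5Q})$ solves $Lv=0$ and has zero trace on the graph, then
\[
\langle\N^{\ell(Q)}v\rangle_{s,Q}\le C\fint_{\widehat{5Q}}|v| .
\]
\end{lemma}

\begin{proof}
Normalize the average on the right to be $1$. For $P\in\D_k(Q)$ let
\[
b_P:=\sup\{|v(y)|:y'\in2P,\ \ell(P)/2\le t(y)\le\ell(P)\}.
\]
Then $(\N^{\ell(Q)}v)^s\le\sum_k\sum_{P\in\D_k(Q)}b_P^s\mathbf 1_P$ a.e.\ on $Q$. With $V$ as in Theorem~\ref{known}(ii) we have $|v(y)|\le t(y)V(y')$. Interior estimates therefore give $b_P^q\le C\ell(P)^q\fint_{3P}V^q$, and so $\sum_{P\in\D_k(Q)}b_P^q\le C2^{k(d-q)}$. Since $s>q$,
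\[
\sum_{P\in\D_k(Q)}b_P^s\,w(P)\le C2^{ks(d/q-1)}2^{-k\beta}w(Q),
\]
which is summable in $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{suff}]
Let $f\in{\rm Lip}_c$ be supported in a cube $Q_0$. For each cube $Q$ take a Lipschitz cutoff $\mathbf 1_{5Q}\le\chi_Q\le\mathbf 1_{6Q}$, and put
\[
u_Q:=u_{\chi_Qf},\qquad a_Q:=\Big(\fint_{6Q}|f|^{q'}\Big)^{1/q'},\qquad h_Q:=(\N u_Q)^{q'}+|f|^{q'}\mathbf 1_{6Q}.
\]
By Theorem~\ref{known}(i), $\int h_Q\le Ca_Q^{q'}|Q|$. Select the maximal dyadic $P\subset Q$ with $\fint_{6P}h_Q>Aa_Q^{q'}$. For a large constant $A$ their total measure is at most $|Q|/2$. On the remaining set $F_Q\subset Q$ we have $\N u_Q\le Ca_Q$ a.e.

Let $P$ be selected. Then $\fint_{6P'}h_Q\le Ca_Q^{q'}$ for all dyadic $P'$ with $P\subset P'\subset Q$. Since $|u_Q(y)|\le\N u_Q$ on the ball $B(y',t(y)/2)$, it follows that $|u_Q(y)|\le Ca_Q$ whenever $x'\in P$, $y\in\Gamma(x')$ and $\ell(P)<t(y)\le\ell(Q)$. Moreover $v_P:=u_Q-u_P$ has zero trace over $5P$, and
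\[
\fint_{\widehat{5P}}|v_P|\le\fint_{5P}(\N u_Q+\N u_P)\le Ca_Q .
\]
Put $g_Q:=Ca_Q\mathbf 1_Q+\sum_P\mathbf 1_P\N^{\ell(P)}v_P$. By the above and Lemma~\ref{RH},
\[
\mathbf 1_Q\N^{\ell(Q)}u_Q\le g_Q+\sum_P\mathbf 1_P\N^{\ell(P)}u_P,\qquad\langle g_Q\rangle_{s,Q}\le Ca_Q .
\]

Iterating from $Q_0$ gives $\N^{\ell(Q_0)}u_f\le\sum_Qg_Q$ a.e.\ on $Q_0$. The sets $F_Q$ are pairwise disjoint and $w(Q)\le Cw(F_Q)$. Let $\M_w$ be the dyadic maximal operator for $w\,dx'$. For $0\le h\in L^{p'}(w)$,
\begin{align*}
\sum_Q\int g_Qhw&\le C\sum_Qa_Q\langle h\rangle_{s',Q}\,w(F_Q)\\
&\le C\int\M(|f|^{q'})^{1/q'}\M_w(h^{s'})^{1/s'}w\le C\|f\|_{L^p(w)}\|h\|_{L^{p'}(w)},
\end{align*}
because $w\in A_{p/q'}$ and $s'<p'$. Letting $Q_0\uparrow\R^d$ proves \eqref{est}. Existence for general $f$ follows by density.

For uniqueness, let $u$ solve \eqref{BVP} with datum $0$. The translate $u^\varepsilon:=u(\cdot+\varepsilon e_n)$ has a locally Lipschitz trace $f^\varepsilon$, and $\N u^\varepsilon\le\N u$. By dominated convergence $f^\varepsilon\to0$ in $L^p(w)$. Apply Lemma~\ref{RH} to $u^\varepsilon-u_{\chi_Qf^\varepsilon}$ and let $\varepsilon\to0$, using \eqref{est} and Fatou's lemma. We get
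\[
\|\mathbf 1_Q\N^{\ell(Q)}u\|_{L^s(w)}\le Cw(Q)^{1/s}\fint_{5Q}\N u\le Cw(Q)^{1/s-1/p}\|\N u\|_{L^p(w)} .
\]
The right side tends to $0$ as $Q\uparrow\R^d$.
\end{proof}

\section{Tools for Necessity: Harmonic Measure}\label{S4}

Fix a Borel set $E\subset\R^d$. A \emph{pit} over a cube $Q$ is a Lipschitz function $\varphi\le0$ that vanishes off $4Q$. Associate with it the domain
\[
\{x:x'\in4Q,\ \varphi(x')<x_n<2\ell(Q)\}
\]
and the pole $x_Q:=(c_Q,\ell(Q))$. Let $H_M(Q)$ be the supremum, over all $M$-Lipschitz pits, of the harmonic measure at $x_Q$ of the part of the graph above $E\cap Q$. The pit $\varphi=0$ shows that
\begin{equation}\label{Hflat}
H_M(Q)\ge c\,|E\cap Q|/|Q| .
\end{equation}

Let $\mathcal P$ be a finite family of disjoint subcubes of $Q$. Rescale $Q$ to unit size, let $\rho$ be normalized Lebesgue measure on $\bigcup\mathcal P$, and set
\[
\xi(\mathcal P):=\sum_{P\in\mathcal P}\frac{|P|}{|Q|},\qquad I(\mathcal P):=1+\|\rho\|^2_{H^{-1}(\R^d)}\le1+\frac1{\xi(\mathcal P)} .
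\]

\begin{theorem}[First tool for necessity]\label{slow}
For each $0<\eta<40^{-d}$ there is $M=M(n,\eta)$ with the following property. If the cubes $20P$, $P\in\mathcal P$, are disjoint and $\eta^2\le\xi(\mathcal P)\le\eta$, then
\[
H_M(Q)\ge c\,\frac{\xi(\mathcal P)^{1/2}}{I(\mathcal P)}\,\min_{P\in\mathcal P}H_M(P),
\]
where $c>0$ depends only on $n$.
\end{theorem}

It is essential that the same $M$ occurs on both sides, and that $c$ is independent of $\eta$.

\begin{proof}
Take $Q=(-\frac12,\frac12)^d$, so that $20P\subset2Q$ for $P\in\mathcal P$. Constants without a subscript depend only on $n$.

\emph{Step 1: a free boundary problem.} With a small $\kappa=\kappa(n)$, put
\[
\theta:=\kappa I^{-2},\qquad T:=\log\frac1\theta,\qquad Z:=3Q\times(-T,1),\qquad
\mathsf q(x')^2:=\theta\Big(1+\xi^{-1}\sum_P\mathbf 1_{8P}(x')\Big).
\]
The quantities $T$, $\mathsf q$ and $1/\mathsf q$ are bounded in terms of $\eta$. Let $g(x'):=\prod_i\cos(\pi x_i/3)$ and $\mu:=\pi\sqrt d/3>1$. The function
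\[
u_0:=g(x')\,\frac{\sinh\mu(x_n+T)}{\sinh\mu(1+T)}
\]
is harmonic. Among the minimizers of
\[
\mathcal J(u):=\int_Z|\nabla u|^2+\mathsf q^2\mathbf 1_{\{u>0\}},\qquad u\in u_0+H^1_0(Z),
\]
choose one, $u$, with the largest integral. By Theorem~\ref{ACthm}, $0\le u\le u_0\le g$.

The function $u$ is nondecreasing in $x_n$. Indeed, extend it by $0$ below $Z$ and by $g$ above $Z$, and let $u^s:=u(\cdot-se_n)$ with $s>0$. Both $\max\{u,u^s\}$ and $\min\{u,u^s\}(\cdot+se_n)$ are admissible, and their values of $\mathcal J$ add up to $2\mathcal J(u)$. So the former is a minimizer, and it must equal $u$.

Define $\phi(x'):=\max\{x_n\le0:u(x',x_n)=0\}$ on $3Q$. Then $\{u>0\}\subset\{x_n>\phi\}$, and $(x',\phi(x'))$ is a free boundary point whenever $-T<\phi(x')<0$. For $x_n\le-T+3$ we have $u\le C\theta$, while $\mathsf q\ge\theta^{1/2}$. So for small $\kappa$, Theorem~\ref{ACthm} gives $\phi\ge-T+2$ on $2Q$.

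\emph{Step 2: good cubes.} Since $u_0$ is harmonic and $\mathcal J(u)\le\mathcal J(u_0)$,
\[
\int_Z|\nabla(u_0-u)|^2\le C\theta T\le C\theta^{1/2}.
\]
Let $B$ be the union of those $P$ on which $\phi>-1$. On $B\times(-2,-1)$ we have $u=0$ and $u_0\ge c$. Hence
\[
c\rho(B)\le\int_{-2}^{-1}\!\int(u_0-u)\,d\rho\,dx_n\le CI^{1/2}\theta^{1/4}=C\kappa^{1/4}.
\]
Fix $\kappa$ so that $\rho(B)\le1/4$.

Let $\nu$ be the projection to $\R^d$ of the positive measure $\Delta u$ restricted to $2Q\times(-T+1,\frac12)$. Since $0\le u\le1$, its mass is at most $CT$. By the weak $(1,1)$ inequality there is $A_\eta$ such that the cubes $P$ contained in $\{\M\nu>A_\eta\}$ have total $\rho$-measure at most $1/4$. Discard these and the cubes in $B$, and call the others \emph{good}. The good cubes have total measure at least $\xi/2$.

We claim that for good $P$,
\begin{equation}\label{osc}
|\phi(x')-\phi(c_P)|\le C_\eta\big(|x'-c_P|+\ell(P)\big),\qquad x'\in3Q .
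\end{equation}
Let $\ell(P)\le s\le1/4$, and let $O$ be the oscillation of $\phi$ on $B(c_P,s)$. At each height strictly between the infimum and the supremum of $\phi$ there, the horizontal disc over $B(c_P,s)$ contains a zero of $u$ and a point where $u>0$. It therefore contains a free boundary point. This produces at least $O/s-1$ disjoint balls of radius $s/2$ centered on the free boundary. By \eqref{mass},
\[
(O/s-1)\,c_\eta s^d\le\nu(B(c_P,2s))\le CA_\eta s^d .
\]
Together with $-T\le\phi\le0$, this proves \eqref{osc}.

\emph{Step 3: a Lipschitz minorant with plateaus.} For good $P$ let
\[
h_P:=\inf_{x'\in3Q}\big(\phi(x')+M\dist(x',4P)\big).
\]
Off $5P$ we have $\dist(x',4P)\ge c(|x'-c_P|+\ell(P))$. So if $M$ is large in terms of $\eta$, \eqref{osc} allows us to restrict the infimum to $5P$. Hence $-T+2\le h_P\le-1$ and $|h_P-\phi(c_P)|\le C_\eta\ell(P)$. Define
\[
\varphi_0(x'):=\max\Big\{-T,\ -M\dist\big(x',(4Q)^c\big),\ \max_{P\ \rm good}\big(h_P-M\dist(x',4P)\big)\Big\}.
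\]
This is an $M$-Lipschitz pit over $Q$, and $\varphi_0\le\phi$ on $3Q$ once $M\ge2T$.

For distinct good $P,P'$ put $\delta:=|c_P-c_{P'}|+\ell(P)+\ell(P')$. Then $\dist(8P,4P')\ge c\delta$, while $|h_P-h_{P'}|\le C_\eta\delta$. Consequently, for $M$ large, $\varphi_0\le h_P$ on $8P$, with equality on $4P$. This fixes $M$.

For each good $P$ choose an $M$-Lipschitz pit $\varphi_P$ over $P$ which realizes at least half of $H_M(P)$. Since $\varphi_0$ is constant on each $4P$, the function $\varphi:=\varphi_0+\sum_P\varphi_P$ is again an $M$-Lipschitz pit over $Q$. Let $D$ be its domain. Then $D$ contains $\{u>0\}$, the boxes $8P\times(h_P,1)$, and the domain of each $\varphi_P$ translated by $h_Pe_n$.

\emph{Step 4: harmonic measure.} Let $G$ be the Green function of $D$. Since $G(x_Q,\cdot)\ge c$ on $3Q\times\{1\}$, the maximum principle in $\{u>0\}$ gives $G(x_Q,\cdot)\ge cu$.

For good $P$ pick $y'\in5P$ with $\phi(y')\le h_P+\ell(P)$. Apply \eqref{growth} on the ball of radius $\ell(P)/2$ about $(y',\phi(y'))$, where $\mathsf q^2\ge\theta/\xi$. This gives a point at which $u\ge c(\theta/\xi)^{1/2}\ell(P)$. By monotonicity the same bound holds at the point above it at height $h_P+2\ell(P)$. With $x_P^*:=x_P+h_Pe_n$, Harnack's inequality in the box over $8P$ yields
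\[
G(x_Q,x_P^*)\ge c(\theta/\xi)^{1/2}\ell(P).
\]

The harmonic measure in $D$ of the graph above $E\cap P$ is at least $cH_M(P)$ on $B(x_P^*,\ell(P)/4)$. By the maximum principle, its value at $x_Q$ is at least
\[
cH_M(P)\,\ell(P)^{n-2}G(x_Q,x_P^*)\ge c(\theta/\xi)^{1/2}|P|\,H_M(P).
\]
Summing over the good cubes completes the proof.
\end{proof}

\section{Tools for Necessity: Concentration on a Prescribed Set}\label{S5}

Let $m:=\lceil n/2\rceil$, so that $d+1\le2m\le d+2$. Fix $\Psi\in C_c^\infty(B(20e_1,1))$ which does not vanish identically on $\{x_n=0\}$.

For a closed set $K\supset\{x_n\le0\}$, let $\mathcal V(K)$ be the Hilbert space of all $\psi\in H^m_{\rm loc}(\R^n)$ with $\nabla^m\psi\in L^2$ and $\psi=0$ a.e.\ on $K$. Let $\psi_K$ minimize $\|\nabla^m(\Psi-\psi)\|_2^2$ over $\mathcal V(K)$, and call the minimum $e(K)$. By orthogonality, for $K\subset K'$,
\begin{equation}\label{pyth}
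e(K')-e(K)=\|\nabla^m(\psi_K-\psi_{K'})\|_2^2=\min_{\phi\in\mathcal V(K')}\|\nabla^m(\psi_K-\phi)\|_2^2 .
\end{equation}

\begin{theorem}[Second tool for necessity]\label{fast}
There is a cube $Q_*$ centered at the origin, depending only on $n$, with the following property. For each $\varepsilon>0$ there are $c>0$ and a power of two $R$ such that, if $k\ge0$, $r=R^{-k}$, and $N\ge1$ dyadic subcubes of $Q_*$ of side $r\ell(Q_*)$ are given, then one can find
\begin{itemize}
\item an $R$-Lipschitz function $0\le\varphi\le1$ supported in the unit ball, and
\item a set $Y$ of at least $r^\varepsilon N$ points of its graph, lying above centers of the given cubes,
\end{itemize}
for which the following holds. Let $K:=\{x_n\le\varphi\}$ and $B_y:=B(y+\frac r4e_n,\frac r8)$. For each $y\in Y$ we have $t\ge r/8$ on $B_y$, and
\begin{equation}\label{conc}
\min\Big\{\fint_{B_y}|\nabla^m\psi_K|,\ \frac1r\fint_{B_y}|\nabla^{m-1}\psi_K|\Big\}\ge c\,r^\varepsilon(Nr^d)^{-1/2}.
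\end{equation}
\end{theorem}

The proof is an induction on scales. We first describe the local picture that it reproduces. Write $\C_s:=\{|x'|<s,\ |x_n|<s\}$ and $\C_s(y):=y+\C_s$. A \emph{summit} is a set
\[
\{x_n\le-h\}\cup\{x_n\le0,\ |x'|\le a-bx_n\},\qquad 1\le a\le2,\quad 0\le b\le1,\quad 0\le h\le8 .
\]
Within $\C_1$ every summit coincides with $\{x_n\le0\}$.

Let $\F$ be the set of $\psi\in H^m(\C_8)$ for which there is a summit $\Sigma$ such that:
\begin{itemize}
\item $\psi=0$ a.e.\ on $\Sigma$;
\item $\int\nabla^m\psi\cdot\nabla^m\phi=0$ for all compactly supported $\phi\in H^m(\C_8)$ vanishing on $\Sigma$;
\item $\int_{\C_3}|\nabla^m\psi|^2\ge\gamma_1$ and $\int_{\C_8}|\nabla^m\psi|^2\le\gamma_2$.
\end{itemize}
Here $\gamma_1,\gamma_2$ are the dimensional constants in \eqref{low} and \eqref{up} below. They come from Poincar\'e's inequality and elliptic estimates, and do not depend on $\F$.

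We decrease $\gamma_1$ and increase $\gamma_2$ so that $\psi_{K_0}\in\F$ for $K_0:=\{x_n\le0\}$. This is possible because $\psi_{K_0}\not\equiv0$ on $\C_3$. Otherwise the polyharmonic function $\Psi-\psi_{K_0}$ would vanish in the whole upper half-space, and $\Psi$ would have zero trace.

Put $D:=\C_{1/2}\cap\{x_n>0\}$. By boundary regularity, $\F$ is bounded in every $C^j(\overline D)$. So its closure $\overline\F$ in $C^m(\overline D)$ is compact. Its elements are smooth on $\overline D$, analytic in $D$, and vanish to order $m$ on $\{x_n=0\}$.

\begin{lemma}\label{cpt}
The zero function is not in $\overline\F$. Consequently the integrals of $|\nabla^m\psi|$ and $|\nabla^{m-1}\psi|$ over $B(\frac14e_n,\frac18)$ are bounded below on $\F$.
\end{lemma}

\begin{proof}
Suppose $\psi_i\in\F$ tend to $0$ on $D$. Along a subsequence the parameters of the summits converge, and $\psi_i\to\psi$ in $H^{m-1}(\C_8)$. The limit vanishes on the limiting summit. It is polyharmonic on the rest of $\C_8$, which is connected and contains $D$. Hence $\psi=0$. Testing the equation with a cutoff times $\psi_i$ gives $\gamma_1\le C\|\psi_i\|_{H^m}\|\psi_i\|_{H^{m-1}}\to0$, a contradiction.

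By analyticity and the vanishing on $\{x_n=0\}$, no element of $\overline\F$ is a polynomial of degree less than $m$ on a ball. The second assertion now follows by compactness.
\end{proof}

A member of $\F$ may vanish on the vertical axis, where the next towers are to be built. The next lemma repairs this with one auxiliary spike.

Let $\|\cdot\|_*$ be the norm of $L^2(0,\frac14)$. Since $H^m(\R^d)\subset C^{1/2}$, every $W\in H^m(\C_1)$ that vanishes for $x_n<0$ satisfies
\begin{equation}\label{trace}
\|W(z,\cdot)\|_*+\frac{\|W(z,\cdot)-W(\tilde z,\cdot)\|_*}{|z-\tilde z|^{1/2}}\le C\|\nabla^mW\|_{L^2(\C_1)},\qquad|z|,|\tilde z|\le\tfrac12 .
\end{equation}

\begin{lemma}\label{spike}
There are $\sigma,c_0\in(0,\frac14)$ and a partition of $\F$ into finitely many classes with the following properties. Each class carries a number $\beta\ge0$ and a set $A\subset\overline D\cap\{|x'|>\sigma\}$, which is either empty or a solid circular cone standing on $\{x_n=0\}$. For every $\psi$ in the class:
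\begin{enumerate}
\item[(i)] some $V\in H_0^m(\C_1)$ vanishes for $x_n<0$, equals $\psi$ on $A$, and has $\|\nabla^mV\|_2\le\beta$;
\item[(ii)] if $W\in H^m(\C_1)$ vanishes for $x_n<0$, equals $\psi$ on $A$, and has $\|\nabla^mW\|_{L^2(\C_1)}\le2\beta$, then $\|(\psi-W)(z,\cdot)\|_*\ge c_0$ for all $|z|\le\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
By compactness it suffices to treat all $\psi\in\F$ near a given $\psi^*\in\overline\F$. By \eqref{trace} applied to $\psi-W$, it suffices to prove (ii) for $z=0$, with $A$ disjoint from the axis. If $\psi^*(0,\cdot)\not\equiv0$, take $A=\emptyset$ and $\beta=0$.

Otherwise, by analyticity and Taylor's formula, there are $j\ge1$, a unit vector $\omega\in\R^d$ and a function $g$ with $\|g\|_*>0$ such that
\[
\psi^*(s\omega,\cdot)=s^jg+O(s^{j+1})\quad\text{in }C^m[0,\tfrac12].
\]
Put $z_0:=s\omega$, with $s$ small. Take $\chi\in C_c^\infty(\C_{1/2})$ equal to $1$ on $\C_{1/3}$. Take also a cutoff $\vartheta_\delta(x')$ equal to $1$ for $|x'-z_0|\le\delta^2$ and to $0$ for $|x'-z_0|\ge\delta$, with $|\nabla^i\vartheta_\delta|\le C|x'-z_0|^{-i}/\log(1/\delta)$ for $1\le i\le m$. Set
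\[
V:=\chi\cdot\big[\psi(z_0,x_n)+\vartheta_\delta(x')\big(\psi(x)-\psi(z_0,x_n)\big)\big].
\]
For $\psi=\psi^*$ the first term has $H^m$ norm less than $C_*s^j=:\beta$, where $C_*$ is independent of $s$. The squared $H^m$ norm of the second term is at most
\[
C\delta^d+\frac{C}{\log^2(1/\delta)}\int_{\delta^2}^\delta\varrho^{\,d+1-2m}\,d\varrho ,
\]
which tends to $0$ with $\delta$ because $2m\le d+2$.

Let $A$ be the cone with apex $(z_0,\frac14)$ and base radius $\delta^2$. For small $\delta$, (i) holds for $\psi^*$ with strict inequality. It then holds for all nearby $\psi$.

For $W$ as in (ii), \eqref{trace} gives
\[
\|(\psi-W)(0,\cdot)\|_*\ge\|\psi(z_0,\cdot)\|_*-Cs^{1/2}\beta-\|\psi(0,\cdot)\|_* .
\]
If $s$ was chosen small, the right side exceeds $\frac12s^j\|g\|_*$ for $\psi=\psi^*$, and hence for all nearby $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fast}]
Choose $Q_*\subset\{|x'|\le\sigma/2\}$. Let $R$ be large and $S:=(\log R)^3$. The dyadic subcubes of $Q_*$ of side $R^{-i}\ell(Q_*)$ are said to have level $i$. The given cubes and their ancestors form a tree.

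We prune this tree from the bottom up. In each cube of level $i$, keep only the children in the most populated congruence class modulo $\lceil4S/\ell(Q_*)\rceil$. Then sort the cubes of level $i$ by the dyadic size of their number of children, keep the class with the most children, and trim to a common number $N_i$. After pruning, the centers of siblings of level $i+1$ are at least $4SR^{-i-1}$ apart, and
\begin{equation}\label{prune}
(CS^d\log R)^{-k}N\le N_0\cdots N_{k-1}\le N .
\end{equation}

We construct closed hypographs $K_i$ of $R$-Lipschitz functions, finite sets $Y_i$ lying above centers of level $i$ cubes of the tree, and numbers $\lambda_i$. With $r_i:=R^{-i}$, we require that the cylinders $\C_{8r_i}(y)$, $y\in Y_i$, have disjoint projections. We also require that for $y\in Y_i$ the set $(K_i-y)/r_i$ agree with a summit in $\C_8$, and that
\begin{equation}\label{ind}
\psi_{K_i}(y+r_i\,\cdot)\big/(\lambda_ir_i^m)\in\F
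\end{equation}
with that summit. We start from $K_0$, $Y_0=\{0\}$ and $\lambda_0=1$. The induction will give, for dimensional constants $c,\kappa>0$,
\begin{equation}\label{rec}
\#Y_{i+1}\ge cN_i\,\#Y_i,\qquad\lambda_{i+1}^2r_{i+1}^d=\kappa N_i^{-1}\lambda_i^2r_i^d .
\end{equation}
For large $R$, the theorem then follows from \eqref{prune}--\eqref{rec} and Lemma~\ref{cpt}.

To carry out the induction step, rescale everything, including $\Psi$, so that $r_i=\lambda_i=1$. Write $\delta:=1/R$.

\emph{Step 1: spikes.} Keep the subset $Y'\subset Y_i$ for which the functions \eqref{ind} lie in the most populated class of Lemma~\ref{spike}. Let $K':=K_i\cup\bigcup_{y\in Y'}(y+A)$ and $W:=\psi_{K_i}-\psi_{K'}$. By (i) and \eqref{pyth}, $\|\nabla^mW\|_2^2\le\beta^2\#Y'$. So (ii) applies at every point of a set $Y''\subset Y'$ with $\#Y''\ge\frac12\#Y'$. For $y\in Y''$,
\begin{equation}\label{nondeg}
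\int_{\C_1(y)}|\nabla^m\psi_{K'}|^2\le C,\qquad\|\psi_{K'}(z,y_n+\cdot)\|_*\ge c_0\quad\text{if }|z-y'|\le\sigma .
\end{equation}

\emph{Step 2: towers.} For each $y\in Y''$ and each of the $N_i$ child centers $z$, consider the tower
\[
\{x:0\le x_n-y_n\le h_z,\ |x'-z|\le\delta(2-(x_n-y_n))\},\qquad0\le h_z\le\tfrac12 .
\]
Let $K(h)$ be the union of $K'$ and all the towers. Spikes and towers stand on disjoint flat pieces of the graph. So for large $R$, the set $K(h)$ is the hypograph of an $R$-Lipschitz function.

Put $\mu:=\kappa/N_i$ and choose the heights to minimize
\begin{equation}\label{mink}
e(K(h))-\mu\sum_zh_z .
\end{equation}
A minimizer exists because $h\mapsto e(K(h))$ is lower semicontinuous, by weak compactness. Let $K_{i+1}$ be the resulting set and $\psi:=\psi_{K_{i+1}}$.

Comparison with $h=0$ gives $\|\nabla^m(\psi_{K'}-\psi)\|_2^2\le\frac\kappa2\#Y''$. Thus at least half of the $y\in Y''$ satisfy
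\[
\int_{\C_1(y)}|\nabla^m(\psi_{K'}-\psi)|^2\le\kappa .
\]
From now on consider only such $y$. If a tower above $y$ had $h_z\ge\frac14$, then $\psi$ would vanish along its axis, and \eqref{trace} and \eqref{nondeg} would give $c_0\le C\kappa^{1/2}$. Fix $\kappa$ so small that this is impossible. Then all towers above $y$ have $h_z<\frac14$, and $\|\psi\|_{H^m(\C_1(y))}\le C$.

For such a tower let $\hat z:=(z,y_n+h_z)$ and $\mathcal E_z(s):=\int_{\C_s(\hat z)}|\nabla^m\psi|^2$.

\emph{Step 3: raising a tower.} Increase $h_z$ by $\delta$. By minimality in \eqref{mink}, $e$ increases by at least $\mu\delta$. On the other hand, let $\chi$ be a cutoff equal to $1$ on $\C_{2\delta}(\hat z)$ and supported in $\C_{3\delta}(\hat z)$. Then $(1-\chi)\psi$ vanishes on the enlarged set. By \eqref{pyth} and Poincar\'e's inequality, which applies since $\psi=0$ on the lower half of $\C_\delta(\hat z)$,
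\begin{equation}\label{low}
\mu\delta\le\|\nabla^m(\chi\psi)\|_2^2\le\gamma_1^{-1}\mathcal E_z(3\delta).
\end{equation}

\emph{Step 4: lowering a tower.} Let $s\le s_0:=S\delta$. For large $R$ we have $s_0\le\sigma/2$, so $\C_s(\hat z)$ meets no spike and no other tower. Decrease $h_z$ by $\min\{s,h_z\}$, and let $\phi$ be the new minimizing function. By \eqref{mink} and \eqref{pyth}, $\|\nabla^m(\psi-\phi)\|_2^2\le\mu s$.

In $\C_s(\hat z)$ the new obstacle is either empty or a horizontal half-space. Interior and flat boundary estimates give
\[
\sup_{\C_{s/8}(\hat z)}|\nabla^m\phi|^2\le C\fint_{\C_s(\hat z)}|\nabla^m\phi|^2 .
\]
Therefore $\mathcal E_z(\vartheta s)\le C\vartheta^n\mathcal E_z(s)+C\mu s$ for $\vartheta\le\frac18$. Since $n\ge3$, we can fix $\vartheta$ with $C\vartheta^n\le\vartheta^2$. Iteration yields
\begin{equation}\label{up}
\mathcal E_z(8\delta)\le\tfrac12\gamma_2\big(S^{-2}\mathcal E_z(s_0)+\mu\delta\big).
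\end{equation}

\emph{Step 5: the energy at scale $s_0$.} We claim that, summing over the towers above $y$,
\begin{equation}\label{slab}
\sum_z\mathcal E_z(s_0)\le Cs_0(\log R)^2 .
\end{equation}
Let $\chi\in C_c^\infty(\C_1(y))$ equal $1$ on $\C_{1/2}(y)$, and put $v:=\chi\psi$. If $\phi\in H^m$ vanishes on $K_{i+1}$, then $\int\nabla^m\psi\cdot\nabla^m(\chi\phi)=0$. Subtract this identity, use Leibniz's rule, and integrate by parts once. This gives
\[
\Big|\int\nabla^mv\cdot\nabla^m\phi\Big|\le C\|\phi\|_{H^{m-1}} .
\]
Since $K_{i+1}$ is a hypograph, we may take $\phi=v-v(\cdot-se_n)$ with $s>0$. With $G:=\nabla^mv$, we obtain
\[
\|G-G(\cdot-se_n)\|_2^2=2\int\nabla^mv\cdot\nabla^m\phi\le Cs .
\]

Let $F:=\bigcup_z\C_{s_0}(\hat z)\subset\C_{1/2}(y)$. The vertical sections of $F$ have length at most $2s_0$. Hence the averages $A_sg:=\fint_0^sg(\cdot-\tau e_n)\,d\tau$ satisfy $\|A_sg\|^2_{L^2(F)}\le(2s_0/s)\|g\|_2^2$. Also $A_sG-A_{2s}G=\frac12A_s(G-G(\cdot-se_n))$. It follows that each of the functions
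\[
G-A_{s_0}G,\qquad A_sG-A_{2s}G\quad(s>0),\qquad A_sG\quad(s\ge1)
\]
has norm at most $Cs_0^{1/2}$ in $L^2(F)$. Telescoping over $s=2^js_0$ proves \eqref{slab}.

By \eqref{slab}, at least half of the towers above $y$ satisfy $\mathcal E_z(s_0)\le C\kappa^{-1}\mu S\delta(\log R)^2$. For large $R$ this is at most $S^2\mu\delta$. Let $Y_{i+1}$ consist of the points $\hat z$ of all such towers. For them, \eqref{low} and \eqref{up} give \eqref{ind} with $\lambda_{i+1}^2\delta^n=\mu\delta$. This is \eqref{rec}, and the induction is complete.
\end{proof}

\section{Return to Second-Order Systems}\label{S6}

\begin{theorem}\label{cons}
Suppose $(T_p)$ holds for all systems. Then for each $\varepsilon>0$,
\begin{equation}\label{lossy}
\frac{w(E)}{w(Q)}\ge c_\varepsilon2^{-j\varepsilon}\Big(\frac{|E|}{|Q|}\Big)^{p/2}\qquad\text{whenever $E$ is a union of cubes of }\D_j(Q).
\end{equation}
Suppose instead that $w$ is doubling and $(T^p)$ holds for all systems. Then $w\in RD_\beta$ for every $\beta<p(n-3)/2$.
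\end{theorem}

We use one family of systems. Let $\mathbb V$ be the space of symmetric $(m-1)$-tensors on $\R^n$. Let $\mathsf P$ be the orthogonal projection of $\R^n\otimes\mathbb V$ onto the orthogonal complement of the symmetric $m$-tensors. For $\zeta>0$, the operator
\[
L_\zeta:=\operatorname{div}\big((I+\zeta^{-1}\mathsf P)\nabla\big),
\]
acting on $\mathbb V$-valued functions, satisfies \eqref{ell}. Denote its bilinear form on $\Omega$ by $a_\zeta$.

Let $\varphi\ge0$ be $R$-Lipschitz, $K:=\{x_n\le\varphi\}$, and $U:=\nabla^{m-1}\Psi$. Define $v_\zeta\in\mathcal H:=\dot H^1_0(\Omega;\mathbb V)$ by
\[
a_\zeta(v_\zeta,\phi)=\int\nabla U\cdot\nabla\phi,\qquad\phi\in\mathcal H .
\]
Since $\mathsf P\nabla U=0$, the function $U-v_\zeta$ is the energy solution for $L_\zeta$ with datum $U|_{\partial\Omega}$.

\begin{lemma}\label{hol}
There is $\zeta_0=\zeta_0(n,R)>0$ such that $\zeta\mapsto v_\zeta$ extends holomorphically to $|\zeta|<\zeta_0$, with $\|\nabla v_\zeta\|_2\le\|\nabla U\|_2$ and $v_0=\nabla^{m-1}\psi_K$.
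\end{lemma}

\begin{proof}
Let $\mathcal T\ge0$ be the operator on $\mathcal H$ given by the form $\int|\mathsf P\nabla v|^2$. Let $v_\infty$ be the element of $\mathcal H$ closest to $U$ in the norm $\|\nabla\cdot\|_2$. Then $v_\zeta=\zeta(\zeta+\mathcal T)^{-1}v_\infty$.

If $v\in\ker\mathcal T$, then $v=\nabla^{m-1}\psi$ on $\R^n$. On the connected interior of $K$, the function $\psi$ is a polynomial of degree at most $m-2$, which we may subtract. So $\ker\mathcal T=\nabla^{m-1}\mathcal V(K)$, and the projection of $v_\infty$ onto it is $\nabla^{m-1}\psi_K$. By the spectral theorem, it remains to show that
\begin{equation}\label{gap}
\dist(v,\ker\mathcal T)\le C(n,R)\|\mathsf P\nabla v\|_2,\qquad v\in C_c^\infty(\Omega;\mathbb V).
\end{equation}

Take $\chi\in C_c^\infty(\{y_n>R|y'|\})$ with integral $1$, and put
\[
b(\xi):=\int_0^\infty\!\!\int y\,\chi(y)e^{-isy\cdot\xi}\,dy\,ds .
\]
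Then $|b(\xi)|\le C/|\xi|$ and $i\xi\cdot b(\xi)=1$. Truncating the integral in $s$ exhibits each multiplier $i\xi_jb_l(\xi)$ as a bounded pointwise limit of Fourier transforms of kernels supported in the cone. These multipliers therefore preserve the $L^2$ functions supported in $\overline\Omega$. The same is then true of
\[
\Pi(\xi)a:=\big(b(\xi)^{\otimes(m-1)}\cdot a\big)\,(i\xi)^{\otimes(m-1)},
\]
so that $\Pi v\in\ker\mathcal T$.

The bounded symbol $I-\Pi(\xi)$ annihilates $\xi^{\otimes(m-1)}$, which spans the kernel of $a\mapsto\mathsf P(\xi\otimes a)$. Hence $|\xi|\,|a-\Pi(\xi)a|\le C|\mathsf P(\xi\otimes a)|$. Now \eqref{gap} follows from Plancherel's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cons}]
Fix $\varepsilon$ and take $R$ from Theorem~\ref{fast}. We may assume that $Q=Q_*$ and $w(Q^\sharp)=1$, where $Q^\sharp:=(-25,25)^d$. All constants below are independent of the original cube, of $E$, and of $k$.

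\emph{Proof of \eqref{lossy}.} Let $k$ be the least integer with $r=R^{-k}\le2^{-j}$. Then $E$ is a union of $N$ cubes of level $k$, where $Nr^d=|E|/|Q|$. Apply Theorem~\ref{fast} to these cubes, and let $P_y$ be the cube below $y\in Y$.

Fix $\zeta>0$. Let $\Phi\in C_c^\infty(\C_{10};\mathbb V)$ have trace $f$ on the graph. Since $a_\zeta(v_\zeta,u_f)=0$, and since $\Phi$ and $U$ have disjoint supports,
\[
a_\zeta(v_\zeta,\Phi)=a_\zeta(v_\zeta,\Phi-u_f)=\int_\Omega\Delta U\cdot u_f .
\]
By $(T_p)$, this is at most $C\int_{Q^\sharp}\N u_f\le C_\zeta\|f\|_{L^p(w)}$ in absolute value. So in $\C_{10}$ the distribution $L_\zeta v_\zeta$ is a measure on the graph, with a density $g$ (relative to $dx'$) supported in $Q^\sharp$ and satisfying $\|g\|_{L^{p'}(w^{1-p'})}\le C_\zeta$.

Subtract from $v_\zeta$ the single layer potential of $g$. What remains is a null-solution in $\C_{10}$ with $L^1$ norm at most $C_\zeta$. The gradient of the fundamental solution is $O(|x|^{-d})$. Hence
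\[
\fint_{B_y}|\nabla v_\zeta|\le C_\zeta\Big(1+\int\frac{|g(x')|\,dx'}{(r+|x'-y'|)^d}\Big)\le C_\zeta\Big(1+(k+1)\inf_{P_y}\M g\Big).
\]
By Lemma~\ref{test}, $w\in A_p$, so $\M$ is bounded on $L^{p'}(w^{1-p'})$. Using H\"older's inequality and \eqref{Ap}, we find
\[
r^d\sum_{y\in Y}\fint_{B_y}|\nabla v_\zeta|\le C_\zeta\Big(|E|+(k+1)\int_E\M g\Big)\le C_\zeta(k+1)w(E)^{1/p}.
\]

Now consider
\[
G(\zeta):=r^d\sum_{y\in Y}\fint_{B_y}\nabla v_\zeta\cdot\frac{\nabla v_0}{|\nabla v_0|}.
\]
By Lemma~\ref{hol}, $G$ is holomorphic and bounded by $Cr^{-n/2}$ in $|\zeta|<\zeta_0$. By \eqref{conc}, $G(0)\ge cr^{2\varepsilon}(Nr^d)^{1/2}$. Apply Lemma~\ref{two} to the family of all such $G$, with $\theta$ small. Since $w(E)^{1/p}\ge cr^d$ by \eqref{Ap}, we obtain $G(0)\le Cr^{-\varepsilon}w(E)^{1/p}$. Therefore
\[
w(E)/w(Q)\ge w(E)\ge c\,r^{3p\varepsilon}(|E|/|Q|)^{p/2}.
\]
As $r\ge2^{-j}/R$ and $\varepsilon$ is arbitrary, this is \eqref{lossy}.

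\emph{Reverse doubling.} Apply Theorem~\ref{fast} to a single cube $P$ of level $k$, and put $G(\zeta):=\fint_{B_y}v_\zeta\cdot v_0/|v_0|$. Then $|G|\le Cr^{-n/2}$ and $G(0)\ge cr^{1-d/2+\varepsilon}$.

Let $\zeta>0$ and $x\in B_y$. Then $\N(U-v_\zeta)\ge|v_\zeta(x)|$ on $B(x',r/16)$, a ball whose $w$-measure is comparable to $w(P)$. So $(T^p)$ gives $|G(\zeta)|\le C_\zeta w(P)^{-1/p}$. By Lemma~\ref{two},
\[
r^{1-d/2+\varepsilon}\le Cr^{-\varepsilon}w(P)^{-1/p}.
\]
Thus $w(P)/w(Q)\le Cr^{p(d-2)/2-2p\varepsilon}$. By doubling, the same bound holds for arbitrary subcubes.
\end{proof}

\section{Proofs of the Main Results}\label{S7}

Estimate \eqref{lossy} deteriorates with the number of scales, so it is not yet a Muckenhoupt condition. Theorem~\ref{slow} has no such loss, but it is efficient only when $I(\mathcal P)$ is small. We now show that each one covers the cases missed by the other.

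\begin{theorem}\label{Aq}
Suppose $(T_p)$ holds for all systems or, if $n=3$, just for $\Delta$. Then $p\ge2$, and $w\in A_s$ for every $s>p/2$.
\end{theorem}

\begin{proof}
Let $\alpha$ be the infimum of the exponents $a$ for which
\begin{equation}\label{alpha}
w(E)/w(Q)\ge c_a(|E|/|Q|)^a\qquad\text{for all cubes $Q$ and measurable }E\subset Q .
\end{equation}
By approximation, it is enough to test finite unions of dyadic subcubes. We have $\alpha\le p$ by \eqref{Ap}. Taking for $E$ the lightest cube of $\D_j(Q)$ shows that $\alpha\ge1$.

For $a>\alpha$, apply \eqref{alpha} to $E=\{x'\in Q:w<\lambda\fint_Qw\}$. This gives $|E|\le C\lambda^{1/(a-1)}|Q|$, and hence $w\in A_s$ for all $s>a$. So it suffices to prove that $\alpha\le p/2$.

Suppose instead that $2\gamma:=\alpha-p/2>0$. Choose $\tau\in(0,1)$ with $p(\frac12+4\tau)<\alpha$, and set $a:=\alpha+\tau^2\gamma/2$. Let $\eta$ be small, put $\Lambda:=\log(1/\eta)$, and let $M=M(n,\eta)$ be as in Theorem~\ref{slow}. Constants without a subscript will not depend on $\eta$.

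Fix a cube $Q_0$ and a nonempty finite union $E$ of its dyadic subcubes. Write
\[
\delta(Q):=\frac{|E\cap Q|}{|Q|},\qquad W(Q):=\frac{w(E\cap Q)}{w(Q)},\qquad H(Q):=H_M(Q).
\]
Apply $(T_p)$ for $\Delta$ on $4Q_0$, above a pit, to Lipschitz data decreasing to $\mathbf 1_{\overline E}$. By the maximum principle,
\begin{equation}\label{WH}
W(Q_0)\ge c_\eta H(Q_0)^p .
\end{equation}

\emph{Step 1: the tree.} If $0<\delta(Q)\le\eta$, the \emph{children} of $Q$ are the maximal dyadic $P\subset Q$ with $\delta(P)\ge\delta(Q)/\eta$. They are finitely many, they cover $E\cap Q$ up to a null set, and they satisfy $\delta(P)<2^d\delta(Q)/\eta$. Consequently, if a dyadic cube $S\subset Q$ contains a child, then
\begin{equation}\label{chil}
\sum_{\text{children }P\subset S}|P|\approx\eta\,\frac{\delta(S)}{\delta(Q)}\,|S| .
\end{equation}
For $S=Q$ the sum lies between $2^{-d}\eta|Q|$ and $\eta|Q|$.

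Let $k$ be the largest integer with $\delta(Q_0)\le(2^{-d}\eta)^k$. Then $k$ generations of descendants of $Q_0$ are defined. Cubes of the last generation have density at least $\delta_*:=2^{-d(k+1)}\eta$.

\emph{Step 2: two kinds of cubes.} Call $S\in\D_j(Q)$ \emph{steep} if it contains a child of $Q$ and $\delta(S)>2^j\eta^{-\tau}\delta(Q)$. Call $Q$ \emph{fast} if the children contained in steep cubes carry at least half of the total measure of the children, and \emph{slow} otherwise. If $n=3$, declare every cube slow.

We attach to $Q$ a family $\mathcal P(Q)$ of its children with the following property. For every subfamily $\mathcal P'$ carrying at least half of the measure of $\mathcal P(Q)$,
\begin{align}
Q\text{ slow:}&\quad W(Q)\ge c\eta^a\min_{\mathcal P'}W,&&H(Q)\ge c\eta^{1/2+\tau}\min_{\mathcal P'}H,\label{sl}\\
Q\text{ fast:}&\quad W(Q)\ge c\Lambda^{-p}\eta^{a-\tau\gamma}\min_{\mathcal P'}W,&&H(Q)\ge c\eta^3\min_{\mathcal P'}H.\label{fa}
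\end{align}
In both cases, Vitali's lemma provides $\mathcal P''\subset\mathcal P'$ of comparable measure, with the cubes $20P$ disjoint.

Let $Q$ be slow. Take for $\mathcal P(Q)$ the children lying in no steep cube, or all the children if $n=3$. Then $\xi(\mathcal P'')\approx\eta$, and the bound for $W$ follows from \eqref{alpha}.

For the bound on $H$, rescale $Q$ to unit size and let $\rho$ be the measure associated with $\mathcal P''$. Suppose $n\ge4$. By \eqref{chil}, $\rho(S)\le C2^j\eta^{-\tau}|S|$ for each $S\in\D_j(Q)$ that contains a member of $\mathcal P''$. The same bound then holds for dyadic subcubes of members. So $\rho(B(x',s))\le C\eta^{-\tau}s^{d-1}$ for $s\le1$. The kernel of $(1-\Delta)^{-1}$ on $\R^d$ is $O(|x'|^{2-d})$, and therefore $I(\mathcal P'')\le C\eta^{-\tau}$. If $n=3$, the kernel is logarithmic and $\rho$ has density at most $C/\eta$, so $I(\mathcal P'')\le C\Lambda\le C\eta^{-\tau}$. In either case Theorem~\ref{slow} gives \eqref{sl}.

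Let $Q$ be fast. Sort the steep cubes by $j$ and by the power of two $\Theta$ with $\Theta\le\delta(S)/\delta(Q)<2\Theta$. Since $2^j\eta^{-\tau}<2\Theta\le C/\eta$, there are at most $C\Lambda^2$ classes. So some class contains children of total measure at least $c\Lambda^{-2}\eta|Q|$. Let these children form $\mathcal P(Q)$. For small $\eta$ we have $\xi(\mathcal P'')\ge\eta^2$. Theorem~\ref{slow}, with $I\le2/\xi$, gives the bound for $H$.

Let $\mathcal S$ consist of the cubes of this class in which $\mathcal P'$ carries at least a quarter of the measure of the children. By \eqref{chil}, $\mathcal P'$ occupies a fraction at least $c\Theta\eta$ of each $S\in\mathcal S$, and $|\bigcup\mathcal S|\ge c\Lambda^{-2}\Theta^{-1}|Q|$. Apply \eqref{alpha} inside each $S$, and \eqref{lossy} with $\varepsilon=\gamma$ to $\bigcup\mathcal S$. Since $a-p/2\ge2\gamma$,
\[
\frac{w(\bigcup\mathcal P')}{w(Q)}\ge c(\Theta\eta)^a\,2^{-j\gamma}(\Lambda^{-2}\Theta^{-1})^{p/2}\ge c\Lambda^{-p}\eta^a\Theta^\gamma\ge c\Lambda^{-p}\eta^{a-\tau\gamma}.
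\]
This proves \eqref{fa}.

\emph{Step 3: counting fast generations.} We claim that each cube $Q$ of generation $k-i$ has an integer $l(Q)\in[0,i]$ such that
\[
W(Q)\ge c\,\delta_*^p\,(c\Lambda^{-p})^i\eta^{ai-\tau\gamma l(Q)},\qquad H(Q)\ge c\,\delta_*\,c^i\eta^{(1/2+\tau)i+3l(Q)} .
\]
For $i=0$ this follows from \eqref{Ap} and \eqref{Hflat}. For the induction step, let $l_0$ be an integer median of $l$ on $\mathcal P(Q)$ with respect to Lebesgue measure. In \eqref{sl} or \eqref{fa}, use $\mathcal P'=\{l\ge l_0\}$ to estimate $W$, and $\mathcal P'=\{l\le l_0\}$ to estimate $H$. The claim follows with $l(Q)=l_0$ if $Q$ is slow and $l(Q)=l_0+1$ if $Q$ is fast.

If $l(Q_0)\ge\tau k$, use the bound for $W(Q_0)$. Otherwise use the bound for $H(Q_0)$ together with \eqref{WH}. Either way,
\[
W(Q_0)\ge c_\eta\big(c\Lambda^{-p}\eta^{a_1}\big)^k,\qquad a_1:=\max\big\{a-\tau^2\gamma,\ p(\tfrac12+4\tau)\big\}<\alpha .
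\]
Take $a_2\in(a_1,\alpha)$, and fix $\eta$ so small that $c\Lambda^{-p}\eta^{a_1}\ge\eta^{a_2}$. Since $\eta^k\ge\delta(Q_0)$, we get $W(Q_0)\ge c_\eta\,\delta(Q_0)^{a_2}$ for all $Q_0$ and $E$. This contradicts the definition of $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume (b), and fix $L$ and $M$. Then $p/q'>p/2\ge1$, so $w\in A_{p/q'}$. Moreover
\[
\max\{p,q\}(d/q-1)<p(d-2)/2 .
\]
This is clear if $p\ge q$. If $p<q$, it follows from $d-q<d-2\le p(d-2)/2$. So Theorem~\ref{suff} applies, and it gives (a) and the well-posedness of \eqref{BVP}.

Conversely, (a) implies (b) by Lemma~\ref{test} and Theorems~\ref{Aq} and~\ref{cons}. If $n=3$, the reverse doubling condition is vacuous, and Theorem~\ref{Aq} uses only the Laplacian.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ri}]
Fix $L$ and $M$. The inequalities in the preceding proof are strict. So Theorem~\ref{suff} applies with some exponent $p_0<p_\X$ and with some exponent $p_1>q_\X$. Boyd's interpolation theorem \cite[Chapter~3]{BS}, applied to the sublinear operator $f\mapsto\N u_f$, gives the estimate in $\X(w)$.

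For necessity let $p:=p_\X=q_\X$, and use Lemma~\ref{test}. Apply Theorem~\ref{Aq} with every exponent above $p$, and the second part of Theorem~\ref{cons} with every exponent in $(1,p)$.
\end{proof}

\appendix
\section{Auxiliary Results}

\begin{theorem}\label{known}
Given a system $L$ and $M<\infty$, there are $q>2$ and $C$ such that the following hold above every $M$-Lipschitz graph.
\begin{enumerate}
\item[(i)] If $f\in{\rm Lip}_c$, then $u_f\to f$ nontangentially a.e., and $\|\N u_f\|_{L^{q'}}\le C\|f\|_{L^{q'}}$.
\item[(ii)] Let $v\in H^1(\widehat{5Q})$ solve $Lv=0$ with zero trace on the graph, and put
\[
V(x'):=\sup_{0<t<2\ell(Q)}|\nabla v(x',\varphi(x')+t)| .
\]
Then $\big(\fint_{3Q}V^q\big)^{1/q}\le C\ell(Q)^{-1}\fint_{\widehat{5Q}}|v|$.
\end{enumerate}
\end{theorem}

Both statements are standard consequences of the solvability of the Dirichlet and regularity problems for exponents near $2$ in bounded Lipschitz domains \cite{Ga}. For (i), apply the Dirichlet estimate in the boxes $\widehat Q$, which have a common Lipschitz character, and let $Q\uparrow\R^d$. The variational solutions in the boxes converge to $u_f$. Statement (ii) is \cite[(2.13)--(2.14)]{S4}, after a covering argument and the usual replacement of the $L^2$ average of $v$ by its $L^1$ average.

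\begin{theorem}[{\cite[\S\S1--3]{AC}}]\label{ACthm}
Let $Z$ be a bounded Lipschitz domain, let $\mathsf q$ be measurable and bounded between positive constants, and let $0\le u_0\in H^1(Z)$. Then $\int_Z|\nabla u|^2+\mathsf q^2\mathbf 1_{\{u>0\}}$ has minimizers in $u_0+H^1_0(Z)$. They are nonnegative, continuous, subharmonic, and harmonic where positive. There are dimensional constants $c,C$ such that, for balls $B_s\Subset Z$,
\[
\fint_{\partial B_s}u\le cs\inf_{B_s}\mathsf q\ \Longrightarrow\ u=0\text{ on }B_{s/2},\qquad
\fint_{\partial B_s}u\ge Cs\sup_{B_s}\mathsf q\ \Longrightarrow\ u>0\text{ on }B_s .
\]
\end{theorem}

In particular, for balls centered on the free boundary $Z\cap\partial\{u>0\}$,
\begin{equation}\label{growth}
cs\inf_{B_s}\mathsf q\le\fint_{\partial B_s}u\le Cs\sup_{B_s}\mathsf q .
\end{equation}
The difference between the averages of $u$ over $\partial B_s$ and $\partial B_{\epsilon s}$ is at most $C(\epsilon s)^{2-n}\Delta u(B_s)$. Taking $\epsilon$ small, we obtain
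\begin{equation}\label{mass}
\Delta u(B_s)\ge c(n,\inf\mathsf q,\sup\mathsf q)\,s^{n-1}.
\end{equation}

The last lemma is a form of the two-constants theorem \cite{Ra}. It requires no control on how the constants depend on $\zeta$.

\begin{lemma}\label{two}
Let $\mathcal G$ be a family of holomorphic functions on $\{|\zeta|<\zeta_0\}$, and let $b_G,B_G>0$ be numbers with $|G|\le B_G$. Suppose that for each $\zeta\in(0,\zeta_0)$ there is $C_\zeta$ with $|G(\zeta)|\le C_\zeta b_G$ for all $G\in\mathcal G$. Then for each $\theta\in(0,1)$,
\[
|G(0)|\le C_\theta\,b_G^{1-\theta}B_G^\theta,\qquad G\in\mathcal G .
\]
\end{lemma}

\begin{proof}
The compact sets
\[
\Sigma_j:=\{\zeta\in[1/j,\zeta_0/2]:|G(\zeta)|\le jb_G\text{ for all }G\in\mathcal G\}
\]
increase to $(0,\zeta_0/2]$. Planar Brownian motion started at $0$ almost surely hits this segment before leaving the disc. So for some $j$, the harmonic measure $\omega$ of $\Sigma_j$ at $0$, relative to the disc minus $\Sigma_j$, is at least $1-\theta$. Subharmonicity of $\log|G|$ gives $|G(0)|\le(jb_G)^\omega B_G^{1-\omega}$. This proves the lemma when $b_G\le B_G$, and the other case is trivial.
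\end{proof}

\end{document}
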